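\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{problem}[theorem]{Problem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}

\begin{document}

\title{Symplectic $4$-orbifolds and the Cartier index of stable surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give an explicit bound, singly exponential in $K^2$, for the local Cartier index of every stable limit of complex surfaces of general type. The limit may be non-normal, and there is no assumption on the geometric genus. For isolated singularities we bound the rational homology balls in a symplectic $4$-manifold with $K=[\omega]$, including the case $b^+=1$ left open by Evans and Smith. For points of the double curve we first remove all isolated singularities by symplectic surgery. Both arguments run an adjunction process on the resolution of a symplectic orbifold, with Seiberg--Witten theory in place of Riemann--Roch.
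\end{abstract}

\tableofcontents

\section{Introduction}

A \emph{stable surface} is a connected complex projective surface $X$ with semi-log-canonical singularities and ample canonical class. We call $X$ \emph{smoothable} if it is the central fibre of a one-parameter $\Q$-Gorenstein family whose other fibres have at most Du Val singularities. Smoothable stable surfaces compactify the moduli space of surfaces of general type \cite{KSB,Al}.

The canonical class of a stable curve is Cartier, and three times this class embeds the curve. On a stable surface only a multiple of $K_X$ is Cartier. Alexeev \cite{Al} proved that this multiple is bounded when $K_X^2$ is fixed, but his proof is by contradiction and gives no value. Special cases of the following problem are treated in \cite{Lee,Ra,ES,RU,FRU}.

\begin{problem}\label{problem}
Bound the Cartier index of a smoothable stable surface $X$ by an explicit function of $K_X^2$.
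\end{problem}

By \cite{KSB}, a point of index greater than $6$ on such a surface is either a \emph{T-singularity} or an \emph{orbifold double point}, that is,
$$
\C^2\big/\tfrac{1}{dp^2}(1,dpq-1)\qquad\text{or}\qquad (xy=0)\subset\C^3\big/\tfrac1p(1,-1,q).
$$
Here $0<q<p$ are coprime, and in both cases the index is $p$. T-singularities with $d=1$ are called \emph{Wahl singularities}. Let $\ell(p,q)$ be the number of curves in the minimal resolution of the Wahl singularity $\frac1{p^2}(1,pq-1)$. Then $p\le 2^{\ell(p,q)}$. Our main result solves Problem \ref{problem}.

\begin{theorem}\label{main}
Let $X$ be a smoothable stable surface.
\begin{enumerate}
\item Every T-singularity of $X$ satisfies $\ell(p,q)\le 15K_X^2+13$. If the nearby fibres have $p_g>0$, then $\ell(p,q)\le 4K_X^2+1$.
\item Every orbifold double point of $X$ satisfies $\ell(p,q)\le 3\cdot10^6K_X^2$.
\end{enumerate}
In particular, the Cartier index of $X$ at each point is at most $2^{3\cdot 10^6K_X^2}$.
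\end{theorem}

\begin{corollary}\label{ample}
Let $X$ be a smoothable stable surface and put $n=2^{3\cdot10^6K_X^2}$. Then $8\,n!\,K_X$ is Cartier and very ample.
\end{corollary}

The earlier explicit bounds concern isolated singularities. Lee \cite{Lee} obtained $\ell\le400(K^2)^4$ under an extra hypothesis on the resolution. Evans and Smith \cite{ES}, building on Khodorovskiy \cite{Kh} and Rana \cite{Ra}, proved $\ell\le4K^2+7$ for Wahl singularities when $p_g>0$. Rana and Urz\'ua \cite{RU} proved the optimal bound $\ell\le4K^2+1$ for non-rational surfaces whose only singular point is a T-singularity. For rational surfaces their inequality contains a further term that they do not bound explicitly. Figueroa, Rana and Urz\'ua \cite{FRU} treat non-rational surfaces with several T-singularities. We know of no earlier explicit bound that covers all isolated singularities when $p_g=0$, or that covers the points of the double curve.

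{\bf Sharpness.} The linear growth in Theorem \ref{main}(1) is necessary, since the degenerations of Horikawa surfaces in \cite{LeP} have $\ell=K^2/2$. We do not claim that $15K^2+13$ is optimal, and we have not tried to optimise the constant in part 2.

\subsection{Symplectic log surfaces and the proof of Theorem \ref{main}}

The method is taken from the work of Lindsay and Panov on symplectic Fano $6$-manifolds \cite{LP}. They make a symplectic $4$-orbifold K\"ahler near its singular locus, resolve it, and choose an almost complex structure $J$ for which the whole preimage of that locus is holomorphic. Seiberg--Witten theory supplies curves for this non-generic $J$, and these stand in for a Mori fibration. We apply this scheme to orbifolds of general type. The gain from leaving algebraic geometry is that isolated singularities can be smoothed independently of each other.

{\bf Isolated singularities.} The Milnor fibre $B_{p,q}$ of the $\Q$-Gorenstein smoothing of a Wahl singularity is a Liouville domain and a rational homology ball. Theorem \ref{main}(1) is a consequence of the next statement.

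\begin{theorem}\label{balls}
Let $(M,\omega)$ be a closed connected symplectic $4$-manifold with $K_M=[\omega]$, and suppose that $B_{p,q}$ embeds symplectically in $M$. If $b^+(M)>1$, then $\ell(p,q)\le4K_M^2+1$. If $b^+(M)=1$, then $\ell(p,q)\le15K_M^2+13\le148$.
\end{theorem}

The hypothesis $K_M=[\omega]$ cannot be dropped \cite{EU}. The proof in \cite{ES} uses Taubes' canonical curve, which need not exist when $b^+=1$. Our substitute is Proposition \ref{decomposition}. It adds to the canonical class of the resolution a controlled multiple of the orbifold canonical class, and writes the sum in terms of a fibre class and exceptional classes. The way we then count exceptional classes, and the separation of the ``bad'' ones, follow \cite{Ra,ES,RU}.

{\bf The double curve.} An orbifold double point gives two dual chains of spheres, one on each branch. If one chain is long, then the other has large canonical degree. We show that, up to an error linear in $K^2$, this degree is inherited from other double points along $(-1)$-spheres. Ampleness of $K_X$ prevents the inheritance from running in a cycle.

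{\bf Outline of the paper.} Section \ref{prelim} collects known facts. Section \ref{logsec} contains the two tools common to both cases. Theorem \ref{balls} is proved in Section \ref{ballsec}, and the double curve is treated in Section \ref{doublesec}. Section \ref{finalsec} assembles the proof. The surgery is described in the appendix.

\section{Preliminaries}\label{prelim}

\subsection{Continued fractions}

We write $[b_1,\dots,b_s]=b_1-1/[b_2,\dots,b_s]$, where all $b_i\ge2$. The following facts are standard; see \cite{Ri}, \cite[\S3]{KSB} and \cite{RU}.

\begin{lemma}\label{fractions}
Let $\frac pq=[b_1,\dots,b_s]$, $\frac p{p-q}=[b^*_1,\dots,b^*_{s^*}]$ and $\frac{p^2}{pq-1}=[n_1,\dots,n_\ell]$.
\begin{enumerate}
\item $\sum(b_i-2)=s^*-1$ and $\ell=s+s^*-1$. Hence $p\le\prod b_i\le2^\ell$.
\item If $b_1=\dots=b_\sigma=2$, then $b_1^*\ge\sigma+1$.
\item $\sum(n_i-2)=\ell+1$. If $n_1=\dots=n_\sigma=2$, then $n_\ell\ge\sigma+2$, and likewise with the two ends exchanged.
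\item Let $D_1,\dots,D_\ell$ be the chain resolving the Wahl singularity, with $D_i^2=-n_i$. The canonical class pulls back to $K+\sum a_iD_i$, where $0<a_i<1$, $a_1+a_\ell=1$ and $(\sum a_iD_i)^2=-\ell$.
\end{enumerate}
\end{lemma}

\subsection{Singularities of stable surfaces}\label{slc}

\begin{theorem}[{\cite[\S\S3--5]{KSB}}; see also \cite{Ha}]\label{list}
A semi-log-terminal singular point of a smoothable stable surface is a Du Val point, a normal crossing point, a pinch point, a T-singularity or an orbifold double point. The first three have index $1$. Every other singular point has index $1$, $2$, $3$, $4$ or $6$.
\end{theorem}

Let $X$ be a non-normal smoothable stable surface. Normalise it, and take the minimal resolution of those singular points that lie on the conductor. Call the result $\widetilde X$, and let $D$ be the reduced preimage of the conductor. The pull-back of $K_X$ is
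$$P=K_{\widetilde X}+\sum_{A\subset D}a(A)A,$$
where $A$ runs over the irreducible components of $D$. Non-exceptional components have coefficient $1$. By \cite[Theorem 4.15]{KM}, the exceptional curves over a point form one of three configurations:
\begin{itemize}
\item[(i)] a chain with coefficients $1$ joining two branches of the conductor;
\item[(ii)] a chain with coefficients $1$ that meets the conductor at one end, together with two $(-2)$-curves of coefficient $\frac12$ attached at the other end;
\item[(iii)] a chain with coefficients in $(0,1)$ that meets the conductor at one end.
\end{itemize}
Configuration (iii) lies over a semi-log-terminal point, hence over an orbifold double point.

Let $C$ be the union of the components with coefficient $1$. The connected components of $D-C$ are called \emph{twigs}. They are the chains in (iii) and the $(-2)$-curves of coefficient $\frac12$ in (ii). We number a twig $T=A_1+\dots+A_s$ so that $A_s$ meets $C$, and call $A_1$ its \emph{tip}. Put $b_i=-A_i^2$ and $\theta(T)=1/[b_1,\dots,b_s]$.

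\begin{lemma}\label{twigs}
\begin{enumerate}
\item $a(A_1)=1-\theta(T)$ and $\sum(1-a(A_i))(b_i-2)\le1$.
\item There is an involution $T\mapsto T^*$ of the set of twigs with $\theta(T)+\theta(T^*)=1$. It exchanges the two twigs over each orbifold double point.
\item Every non-exceptional component $A$ of $C$ has $P\cdot A\ge\frac1{42}$. On each connected component of $\widetilde X$, the number of twigs is at most $126\,P\cdot C$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. Put $\alpha_i=1-a(A_i)$, $\alpha_0=1$ and $\alpha_{s+1}=0$. The equations $P\cdot A_i=0$ read $b_i\alpha_i=\alpha_{i-1}+\alpha_{i+1}$. They give $\alpha_1=\theta(T)$, and their sum gives $\sum\alpha_i(b_i-2)=1-\alpha_1-\alpha_s$.

2. The branches of an orbifold double point are $\frac1p(1,q)$ and $\frac1p(1,p-q)$, and the conductor is the second axis in both. So the two values of $\theta$ add up to $1$. For the twigs in (ii) put $T^*=T$.

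3. Let $\tau$ twigs lie over points of $A$, and let $r_1,\dots,r_\tau\ge2$ be their determinants. By adjunction, $P\cdot A=h+\sum(1-1/r_i)$ for an integer $h\ge-2$. This number is positive. As in Hurwitz's theorem, it is therefore at least $\frac1{42}$. It is at least $\frac16$ if $\tau=4$, and at least $\tau/10$ if $\tau\ge5$. In all cases $\tau\le126\,P\cdot A$.
\end{proof}

\subsection{Curves and Seiberg--Witten theory}

Let $(Y,\Omega)$ be a closed connected symplectic $4$-manifold with a compatible almost complex structure $J$ and canonical class $K$. Put $\Lambda=H^2(Y,\Z)/\mathrm{Tors}$. A \emph{curve} is an irreducible closed $J$-holomorphic curve, and we identify it with its dual class. Distinct curves have non-negative intersection number, which is positive if they meet. Every curve $A$ satisfies $A^2+K\cdot A\ge-2$, with equality exactly for embedded spheres \cite{MS}. A class is \emph{effective} if it is a non-negative integral combination of curves. A real class is \emph{nef} if it is non-negative on all curves.

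\begin{theorem}[\cite{Ta,LL}]\label{SW}
The following hold for every compatible $J$.
\begin{enumerate}
\item If $b^+(Y)>1$, then $K$ is effective.
\item If $b^+(Y)=1$ and $y\in\Lambda$ satisfies $y^2-K\cdot y\ge b_1(Y)$, then $y$ or $K-y$ is effective.
\end{enumerate}
\end{theorem}

Part 2 combines Taubes' theorem with the wall-crossing formula: after a basis of $H_1$ is inserted, the invariants in the two chambers differ by $\pm1$.

When $b^+=1$ we write $\mathcal C=\{x:x^2\ge0,\ x\cdot[\Omega]\ge0\}$. A class in the interior of $\mathcal C$ is positive on $\mathcal C\setminus\{0\}$. In this case we also have $K^2=10-4b_1-b_2$.

\subsection{Contraction sequences}

We blow down only in the lattice, so that $J$ never has to be changed.

\begin{definition}
A \emph{contraction sequence} consists of distinct curves $\Gamma_1,\dots,\Gamma_k$ such that the classes $e_j=\pi_{j-1}\Gamma_j$ satisfy $e_j^2=K\cdot e_j=-1$. Here $\pi_jx=x+\sum_{i\le j}(x\cdot e_i)e_i$ is the orthogonal projection to $\langle e_1,\dots,e_j\rangle^\perp$.
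\end{definition}

\begin{lemma}\label{contract}
\begin{enumerate}
\item If $A\ne A'$ are curves other than $\Gamma_1,\dots,\Gamma_j$, then $A\cdot e_j\ge0$, $\pi_jA\cdot\pi_jA'\ge0$ and $(\pi_jA)^2+K\cdot\pi_jA\ge-2$.
\item Each $\Gamma_j$ is an embedded sphere with $K\cdot\Gamma_j\ge-1$, and equality holds only if $\Gamma_j=e_j$.
\item The class $e_j$ is a non-negative integral combination of $\Gamma_1,\dots,\Gamma_j$ in which $\Gamma_j$ has coefficient $1$. We have $\Gamma_j\cdot e_j=-1$, and $\Gamma_i\cdot e_j=0$ for $i<j$.
\item The support $Z_j$ of this combination is connected. If $i<j$ and $Z_i$ meets $Z_j$, then $Z_i\subset Z_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
By induction, $x=A\cdot e_j=\pi_{j-1}A\cdot\pi_{j-1}\Gamma_j$ is non-negative, and so is $x'=A'\cdot e_j$. Passing from $\pi_{j-1}$ to $\pi_j$ increases the other two expressions in 1 by $xx'$ and $x^2-x$. This proves 1. It also gives $\Gamma_j^2+K\cdot\Gamma_j\le e_j^2+K\cdot e_j=-2$, so $\Gamma_j$ is an embedded sphere. The rest of 2 and 3 follows from $e_j=\Gamma_j+\sum_{i<j}(\Gamma_j\cdot e_i)e_i$.

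A connected part of $e_j$ that misses $\Gamma_j$ would have square zero by 3. This is impossible, since the span of the $e_i$ is negative definite. Finally, suppose that $Z_i$ meets $Z_j$ but is not contained in it. Then some component of $Z_i$ is positive on $e_j$, contrary to 3.
\end{proof}

\section{Symplectic log surfaces}\label{logsec}

\begin{definition}\label{logdef}
A \emph{symplectic log surface} consists of $(Y,\Omega,J)$ as above, a finite union of curves $D$, and coefficients $a(A)\in(0,1]$ for the components $A$ of $D$. We put $P=K+\sum a(A)A$ and require the following.
\begin{enumerate}
\item Every component $A$ of $D$ has $P\cdot A\ge0$, with equality if $a(A)<1$. If $P\cdot A=0$, then $A$ is an embedded sphere with $A^2\le-2$.
\item The components with $a(A)<1$ form disjoint chains. Each chain meets the rest of $D$ at most once, transversally and on an end curve.
\item $P-[\Omega]$ is a non-negative combination of components of $D$ orthogonal to $P$.
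\item Every embedded $J$-holomorphic sphere $E\not\subset D$ has $K\cdot E\le-1$.
\end{enumerate}
\end{definition}

Condition 4 is achieved by a generic perturbation of $J$ in the complement of $D$, since all simple curves not contained in $D$ then become regular \cite{MS}. By condition 3, $P$ is positive on every curve outside $D$, and $P^2=P\cdot[\Omega]>0$. In particular $P$ is nef. We put
$$v=P^2,\qquad Q=K+D.$$
Condition 1 gives $P\cdot Q=v$. A \emph{tip} is a component $A$ with $a(A)<1$ and $A\cdot(D-A)=1$.

\subsection{A decomposition of the canonical class}

The next proposition is a $J$-holomorphic version of the classical adjunction process, or minimal model programme with scaling. For the cone theorem in this setting see Zhang \cite{Zh}.

\begin{proposition}\label{decomposition}
On a symplectic log surface there are a contraction sequence, numbers $c\ge0$ and $w_j\in(0,1]$, and a nef class $N$ with
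\begin{equation}\label{dec}
K+cP=N+\sum_jw_je_j,
\end{equation}
such that one of the following holds.
\begin{itemize}
\item[(a)] $c=0$, all $w_j=1$, and $K\cdot N\ge0$.
\item[(b)] $b^+(Y)=1$, $K\cdot N=-2\mu$ with $\mu\ge0$, and $c^2v\le\max(9,8+4\mu)$. If $\mu=0$, then $N=0$. Otherwise $N=\mu F$, where $F\in\Lambda$, $F^2=0$ and $P\cdot F>0$.
\end{itemize}
\end{proposition}

\begin{proof}
Suppose first that $b^+>1$. Take a maximal contraction sequence and put $N=\pi_kK=K-\sum e_j$. By Theorem \ref{SW}(1), $N$ is a non-negative combination of classes $\pi_kA$. If $N\cdot A<0$ for a curve $A$, then $x=\pi_kA$ has $K\cdot x<0$, and $x^2<0$ by Lemma \ref{contract}(1). The same lemma then forces $x^2=K\cdot x=-1$, contradicting maximality. So $N$ is nef, and $K\cdot N\ge0$ because $K$ is effective. This is (a).

Now let $b^+=1$.

\emph{Step 1: the process.} For a contraction sequence of length $k$ write $R_s=\pi_k(P+sK)$. Suppose we are given $t_0\ge0$ such that $P\cdot e_j\le t_0$ for all $j$, and $R_{t_0}$ is nef and interior to $\mathcal C$. We start from the empty sequence and $t_0=0$. Let $t$ be the supremum of those $s\ge t_0$ for which $R_s$ is nef and lies in $\mathcal C$. If $t=\infty$, then $N=\pi_kK$ is nef and lies in $\mathcal C$, so (a) holds.

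Suppose that $t<\infty$ and $R_t^2>0$. For $s$ slightly larger than $t$ the class $R_s$ is interior to $\mathcal C$, so it is negative on some curve $A$. The class $x=\pi_kA$ is effective and $R_s\cdot x<0\le R_t\cdot x$. Hence $x^2<0$ and $K\cdot x<0$. It follows that $x^2=K\cdot x=-1$ and $0\le R_t\cdot x<s-t$. Only finitely many $x\in\Lambda$ have $x^2=-1$ and $0\le R_t\cdot x\le1$, because $R_t^\perp$ is negative definite. So $R_t\cdot x=0$ once $s$ is close enough to $t$. Append $A$ to the sequence. This leaves $R_t$ unchanged, and $P\cdot x=t$. We may therefore repeat the step with $t_0=t$.

The rank of $\Lambda$ is finite. So, unless (a) occurs, we reach a stage with $R_t^2=0$, and there $t>t_0$. Put $c=1/t$, $N=cR_t$ and $w_j=1-cP\cdot e_j\in(0,1]$. Then (\ref{dec}) holds.

\emph{Step 2: the estimate.} From $0=N^2=N\cdot(K+cP)$ we get $K\cdot N=-cP\cdot N$, which is negative unless $N=0$. Define $\mu$ by $K\cdot N=-2\mu$. Since $c\,\pi_kP=N-\pi_kK$,
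$$c^2v\le c^2(\pi_kP)^2=(\pi_kK)^2+4\mu\le10-(b_2-k)+4\mu.$$
The rank $b_2-k$ of $\pi_k\Lambda$ is at least $1$. It is at least $2$ if the isotropic class $N$ is non-zero. This gives the inequality in (b).

\emph{Step 3: $F=N/\mu$ is integral.} Suppose that $-1<x\cdot F<0$ for some $x\in\Lambda$. By Dirichlet's approximation theorem there are classes $y=nF+x_n\in\Lambda$ with $n\to\infty$ and $x_n\to x$. For these,
$$y^2-K\cdot y=2n(1+x_n\cdot F)+O(1)\longrightarrow\infty.$$
For large $n$, both $y$ and $K-y$ are negative on the nef class $F$. This contradicts Theorem \ref{SW}(2). So the subgroup $\Lambda\cdot F\subset\R$ misses $(-1,0)$. It contains $K\cdot F=-2$, hence it lies in $\Z$. As $\Lambda$ is unimodular, $F\in\Lambda$.
\end{proof}

From now on we fix such a decomposition, and put
$$V=(1+c)v,\qquad m_j=P\cdot e_j,\qquad g_j=Q\cdot e_j.$$
In case (a) we have $V=v$. In case (b),
\begin{equation}\label{Vbound}
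(V-v)^2\le v\max(9,8+4\mu).
\end{equation}
Pairing (\ref{dec}) with $Q$ gives
\begin{equation}\label{pairQ}
K\cdot Q+V-v=N\cdot Q+\sum w_jg_j.
\end{equation}

\subsection{Bad indices}

Define the \emph{contact number} $\kappa_j=\sum A\cdot e_j$, where $A$ runs over the components of $D$ not contained in $Z_j$. It counts the points where these components meet $Z_j$, weighted by the multiplicities in $e_j$.

\begin{lemma}\label{gpos}
We have $0\le g_j$ and $\kappa_j\le g_j+2$. If $g_j=0$, then $\kappa_j=2$ and $\Gamma_j$ is a component of $D$ with $a(\Gamma_j)<1$.
\end{lemma}

\begin{proof}
Since $K\cdot e_j<0$, some curve in $Z_j$ has negative canonical degree. The class $P$ is positive on such a curve, so $m_j>0$. Put $a(\Gamma_j)=0$ if $\Gamma_j\not\subset D$. Lemma \ref{contract}(3) gives $0<m_j\le\kappa_j-1-a(\Gamma_j)$, so $\kappa_j\ge2$. It also gives $g_j=\kappa_j-2$ if $\Gamma_j\subset D$, and $g_j=\kappa_j-1$ otherwise. All the claims follow.
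\end{proof}

We call $j$ \emph{bad} if $g_j=0$. These are the indices that (\ref{pairQ}) does not control. For a single chain, the next lemma corresponds to the classification of bad curves in \cite{ES} and of long diagrams in \cite{RU}.

\begin{lemma}\label{bad}
Let $j$ be bad. Suppose that $Z_j$ contains no curve of coefficient $1$ and no connected component of $D$. Then $Z_j$ contains exactly one curve $E\not\subset D$. It is a $(-1)$-sphere with $D\cdot E=2$, and one of the following holds.
\begin{itemize}
\item[(I)] The rest of $Z_j$ is a string of $(-2)$-spheres beginning at a tip. The curve $E$ meets a component of $D$ outside $Z_j$. It also meets the tip, unless the tip is $\Gamma_j$.
\item[(II)] The rest of $Z_j$ consists of two strings, each beginning at a tip. The curve $E$ meets both tips, unless one of them is $\Gamma_j$ and both have square $-2$.
\end{itemize}
\end{lemma}

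\begin{proof}
Write $e_j=\sum z_AA$. Let $E$ range over the components of $Z_j$ outside $D$. There is at least one, since $K\cdot e_j<0$. By Definition \ref{logdef}(4) and Lemma \ref{contract}(2), each $E$ is one of the classes $e_i$. So these curves are disjoint $(-1)$-spheres. From $P\cdot E>0$ we get $D\cdot E\ge2$.

A component of $D$ in $Z_j$ has $Q$-degree $-1$ if it is a tip, and $0$ otherwise. The equations $E\cdot e_j=0$ and $Q\cdot e_j=0$ therefore read
\begin{equation}\label{balance}
z_E=\sum_{A\subset D}z_A\,A\cdot E,\qquad \sum_Ez_E(D\cdot E-1)=\sum_{\text{tips}}z_A.
\end{equation}
In particular $Z_j$ contains a tip. The components of $D$ in $Z_j$ form disjoint strings. Each string contributes at least $1$ to $\kappa_j=2$, and a string without a tip contributes at least $2$. So there are one or two strings, and each begins at a tip.

Number a string $A_1,\dots,A_s$ from its tip, with multiplicities $z_i$, and put $z_0=z_{s+1}=0$. Then
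\begin{equation}\label{convex}
-A_i^2\,z_i=z_{i-1}+z_{i+1}+\sum_Ez_E\,E\cdot A_i+\varepsilon_i,
\end{equation}
where $\varepsilon_i=1$ if $A_i=\Gamma_j$ and $\varepsilon_i=0$ otherwise. Thus $z$ is convex wherever the last two terms vanish. Let $A_a$ be the first curve that meets some $E$; it exists because $Z_j$ is connected. We claim that
$$z_a\ge z_1,\quad\text{with equality only if $a=1$ or $\Gamma_j=A_1$.}$$
Indeed, $z$ increases strictly until it reaches $A_a$ or $\Gamma_j$. If it reaches $\Gamma_j$ first, then $\Gamma_j=A_1$ and $z_1=1$, because $\Gamma_j$ has multiplicity $1$.

By (\ref{balance}) and the claim,
$$\sum_{\text{tips}}z_A\ \ge\ \sum_Ez_E\ \ge\sum_{\text{strings}}z_a\ \ge\ \sum_{\text{tips}}z_A.$$
So equality holds throughout. Each string meets the union of the curves $E$ exactly once, and it has $z_a=z_1$. Also $D\cdot E=2$. By connectedness there is only one $E$.

Suppose there is one string. Then $E$ meets a component of $D$ outside $Z_j$, and $2=\kappa_j=z_s+z_E$. So $z_E=1$. Now $K\cdot e_j=-1$ gives $K\cdot A_i=0$ for all $i$. This is (I).

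Suppose there are two strings, and $a>1$ in the first. Then $\Gamma_j=A_1$ and $z_1=z_a=1$. Convexity gives $z_2=1$, and (\ref{convex}) gives $A_1^2=-2$. In the second string $E$ meets the tip $A_1'$, and $z_E=1+z_1'$. Convexity, starting from the far end of that string, gives $z_2'<z_1'$. Hence $-(A_1')^2z_1'=z_2'+1+z_1'\le2z_1'$, so $(A_1')^2=-2$. This is (II).
\end{proof}

\section{Proof of Theorem \ref{balls}}\label{ballsec}

\subsection{The orbifold and its resolution}

The boundary of $B_{p,q}$ is the contact link of the Wahl singularity. Its contact form is therefore induced by a star-shaped hypersurface in $\C^2/\Z_{p^2}$. Replace $B_{p,q}$ by the region that this hypersurface encloses. The result is a symplectic orbifold which is flat K\"ahler near its singular point. As in \cite{LP,ES}, take the minimal resolution $Y$ and make the form K\"ahler near the exceptional chain $D=D_1+\dots+D_\ell$. Extend the complex structure from a neighbourhood of $D$ to a compatible $J$, generic outside $D$.

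There is an orthogonal splitting $H^2(Y,\R)=H^2(M,\R)\oplus\langle D_1,\dots,D_\ell\rangle$. Both $K$ and $[\Omega]$ project to $P=K_M=[\omega]$. The class $P-[\Omega]$ is a combination of the $D_i$ that is negative on each $D_i$. As the chain is negative definite, its coefficients are positive. So $(Y,D)$ is a symplectic log surface with $v=K_M^2$. By Lemma \ref{fractions},
\begin{equation}\label{wahl}
K^2=v-\ell,\qquad K\cdot D=\ell+1,\qquad K\cdot Q=v+1,\qquad K\cdot P=v.
\end{equation}
Since $v$ is a positive integer, the theorem is trivial for $\ell\le2$. Assume $\ell\ge3$, and let $W_0$ be the sum of $w_j$ over the bad indices.

\subsection{The contribution of bad indices}

\begin{lemma}\label{half}
We have $2W_0\le\ell$. In case (a) we have $2W_0\le\ell-1$.
\end{lemma}

\begin{proof}
We may assume that there are at least two bad indices. Lemma \ref{bad} applies to each of them, since $\kappa_j=2$ implies $D\not\subset Z_j$. A $(-1)$-sphere $E$ with $D\cdot E=2$ cannot meet both $D_1$ and $D_\ell$, since then $P\cdot E=a_1+a_\ell-1=0$. By Lemma \ref{fractions}(3), at most one end of $D$ has square $-2$. So all bad indices are of type (I), at the same end, say $D_1$.

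Their supports are nested by Lemma \ref{contract}(4), so they contain the same curve $E$. At least one of them has $\Gamma_j\ne D_1$, so $E$ meets $D_1$. Let $j$ be the largest bad index, and write $Z_j=E\cup D_1\cup\dots\cup D_\sigma$. The other component met by $E$ is some $D_b$ with $\sigma<b<\ell$. Put $D^\circ=D_{\sigma+1}+\dots+D_{\ell-1}$.

We claim that some component of $D^\circ$ does not occur in the contraction sequence. Otherwise the cycle $\Theta=E+D_1+\dots+D_b$ could be written as $\sum x_ie_i$ with $x_i\in\Z$. Then $0=\Theta^2+K\cdot\Theta=-\sum x_i(x_i+1)$, so all $x_i\le0$. This contradicts $P\cdot\Theta>0$.

It follows that $D^\circ\cdot e_i\ge0$ for all $i$. Indeed, the only possible negative term is $-1$, from $\Gamma_i\subset D^\circ$. In that case a component of $D^\circ$ outside $Z_i$ meets $Z_i$.

The class $E$ is some $e_{i_0}$, and $i_0$ is not bad. Both $E$ and every bad class are positive on $D^\circ$, because they meet $D_b$. Moreover $D^\circ\cdot e_j=2$. Pairing (\ref{dec}) with $D^\circ$ gives
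$$K\cdot D^\circ\ge w_{i_0}+W_0+w_j.$$
There are at most $\sigma$ bad indices, so Lemma \ref{fractions}(3) gives
$$K\cdot D_\ell\ge\sigma\ge W_0+1-w_j.$$
Adding these, $\ell+1=K\cdot D\ge2W_0+1+w_{i_0}$. In case (a), $w_{i_0}=1$.
\end{proof}

\subsection{End of the proof}

The divisor $2K+D$ in the next lemma is a classical tool for rational curves on rational surfaces \cite{KuM}.

\begin{lemma}\label{twoK}
$N\cdot(2K+D)\ge0$.
\end{lemma}

\begin{proof}
This is clear in case (a). In case (b) we have $1\le K_M^2\le9-4b_1$, so $b_1(Y)=b_1(M)\le2$. For $y=2K+D$, equations (\ref{wahl}) and $D\cdot Q=-2$ give $y^2-K\cdot y=2v\ge b_1$. The class $K-y=-Q$ is negative on $P$, so it is not effective. By Theorem \ref{SW}(2), $y$ is effective.
\end{proof}

\begin{proof}[Proof of Theorem \ref{balls}]
Put $W=\sum w_j$. Pairing (\ref{dec}) with $K$ gives
$$\ell=V-K\cdot N+W.$$
Equation (\ref{pairQ}) gives
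\begin{equation}\label{wahlQ}
V+1\ge N\cdot Q+W-W_0.
\end{equation}
Hence $\ell\le2V+1+W_0-N\cdot(2K+D)\le2V+1+W_0$.

In case (a) we have $V=v$, and Lemma \ref{half} gives $\ell\le4v+1$. This covers $b^+>1$.

In case (b) the same lemma gives $\ell\le4V+2$. By Lemma \ref{twoK} and (\ref{wahlQ}),
$$2\mu=-K\cdot N\le N\cdot Q\le V+1.$$
So (\ref{Vbound}) yields $(V-v)^2\le v(10+2V)$, that is,
$$(V-2v)^2\le3v^2+10v<3\left(v+\tfrac53\right)^2.$$
Thus $\ell<(8+4\sqrt3)v+20/\sqrt3+2<15v+14$. Finally, $v\le9$ when $b^+=1$.
\end{proof}

\section{Orbifold double points}\label{doublesec}

In this section $X$ is a non-normal smoothable stable surface, and we use the notation of Section \ref{slc}. We prove the following.

\begin{theorem}\label{twigbound}
Every twig $T$ satisfies $K_{\widetilde X}\cdot T\le2\cdot633\cdot888\,K_X^2$.
\end{theorem}

Subtract from $P$ a small effective exceptional $\Q$-divisor so that it becomes ample on $\widetilde X$. Apply Lemma \ref{surgery} to each connected component of $\widetilde X$. This removes the remaining singular points and does not change a neighbourhood of $D$. After a generic choice of $J$ outside $D$, we obtain finitely many symplectic log surfaces. Each has $C\ne\emptyset$, and their volumes $v$ add up to $K_X^2$. Fix a decomposition (\ref{dec}) on each of them. Note that $T$ and $T^*$ may lie on different surfaces.

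\subsection{The error term}

Call $j$ \emph{residual} if it is bad, $m_j<\frac1{42}$, and $\Gamma_j$ is not a tip. For a twig $T$ put
$$\gamma(T)=N\cdot T+\sum_{j\text{ not residual}}w_j\sum_{A\subset T}\max(A\cdot e_j,0).$$
Let $\bar\gamma$ be the sum of $\gamma(T)$ over the twigs on all the surfaces.

\begin{lemma}\label{error}
$\bar\gamma\le633\cdot888\,K_X^2$.
\end{lemma}

\begin{proof}
We work on one surface, with $\tau$ twigs. We have $K\cdot P=v-P\cdot C$, so pairing (\ref{dec}) with $P$ gives
\begin{equation}\label{pairP}
P\cdot C+\sum w_jm_j\le V.
\end{equation}
By Lemma \ref{twigs}(3), it follows that $1\le42V$ and $\tau\le126\,P\cdot C\le126V$. By Lemma \ref{twigs}(1), $K\cdot Q=K\cdot P+K\cdot(Q-P)\le v+\tau$. So (\ref{pairQ}) gives
\begin{equation}\label{budget}
N\cdot Q+\sum w_jg_j\le V+\tau.
\end{equation}

Next, $N\cdot D\le3N\cdot Q$. In case (a) this follows from $K\cdot N\ge0$. In case (b) with $\mu>0$, we have $F\cdot D\ge2+P\cdot F>2$. As $F$ is integral, $F\cdot D\ge3$, and the inequality follows. We also get $\mu\le N\cdot Q$.

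We now bound the sum of $w_j\kappa_j$ over the non-residual indices. If $g_j\ge1$, then $\kappa_j\le3g_j$. If $j$ is bad and $m_j\ge\frac1{42}$, then $\kappa_j\le84m_j$. There remain at most $\tau$ indices, each with $\kappa_j=2$. By (\ref{budget}) and (\ref{pairP}),
\begin{align*}
\sum_T\gamma(T)&\le3(V+\tau)+84\sum w_jm_j+2\tau\\
&\le3V+630\,P\cdot C+84\sum w_jm_j\ \le\ 633V.
\end{align*}

It remains to show $V\le888v$, which is clear in case (a). In case (b), (\ref{budget}) gives $\mu\le127V$. Then (\ref{Vbound}) gives
$$V^2-2vV\le(V-v)^2\le v(9+4\mu)\le(378+508)\,vV.$$
So $V\le888v$. Summing over the surfaces proves the lemma.
\end{proof}

\subsection{The graph of twigs}

For a twig $T$ with tip $A_1$, put $\delta(T)=K\cdot T$ and $\beta(T)=K\cdot A_1$.

\begin{lemma}\label{graph}
There is a directed graph on the set of twigs, with solid and dashed arrows, that has the following properties.
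\begin{enumerate}
\item At most one arrow leaves each twig.
\item $\theta$ decreases strictly along solid arrows.
\item Every twig $T$ satisfies
\begin{align*}
\beta(T)&\le\gamma(T)+\sum_{S\to T\text{ solid}}\beta(S),\\
\delta(T)&\le\gamma(T)+\sum_{S\to T\text{ solid}}\delta(S)+\sum_{S\to T\text{ dashed}}\beta(S).
\end{align*}
\end{enumerate}
\end{lemma}

\begin{proof}
Let $j$ be residual. By Lemma \ref{gpos}, $\Gamma_j$ lies in a twig, which we write as $S^*$. Since $m_j<\frac1{42}$, the support $Z_j$ contains no non-exceptional component of $C$. Since $\Gamma_j$ is not a tip, $S^*$ is of type (iii). So $S^*$ is attached to a curve of $C$ outside $Z_j$.

Walk along $S^*$ from $\Gamma_j$ towards $C$. The first curve outside $Z_j$ accounts for one unit of $\kappa_j=2$. This curve is not a tip. If it lies in $S^*$, this unit is cancelled in $S^*\cdot e_j$ by $\Gamma_j\cdot e_j=-1$. So only the second unit of $\kappa_j$ can make $e_j$ positive on a twig or on a tip.

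Suppose that $Z_j$ contains a component of $C$. Every connected component of $C$ contains a non-exceptional curve, so the second unit lies on $C$. Then $e_j$ is non-positive on all twigs and tips, and we discard $j$.

Otherwise Lemma \ref{bad} applies. The curve $E\subset Z_j$ meets the tip of $S^*$ and one more component $G$ of $D$.
\begin{itemize}
\item In type (I), the second unit lies on $G$, and $\Gamma_j$ belongs to the initial string of $(-2)$-curves of $S^*$.
\item In type (II), $G$ is the tip of another twig. The second unit lies on $C$, or on a curve of that twig other than $G$.
\end{itemize}
For fixed $S^*$, all these supports contain the tip of $S^*$, so they are nested. Hence $E$ and $G$ depend only on $S$. If $G$ is defined and lies in a twig $T$, draw an arrow $S\to T$. Make it solid if $G$ is the tip of $T$, and dashed otherwise. Property 1 is clear.

For a solid arrow, Lemma \ref{twigs} gives
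$$0<P\cdot E=-1+(1-\theta(S^*))+(1-\theta(T))=\theta(S)-\theta(T).$$
This is property 2.

The number of indices attached to $S$ is at most the number of curves of $S^*$ other than its tip. By Lemma \ref{fractions}(1), this number is $\delta(S)$. By Lemma \ref{fractions}(2), at most $\beta(S)$ of these indices are of type (I). A dashed arrow involves only indices of type (I), and only indices of type (I) are positive on a tip. Each index contributes at most $w_j\le1$. Pairing (\ref{dec}) with the tip of $T$, and then with $T$, gives property 3.
\end{proof}

\begin{proof}[Proof of Theorem \ref{twigbound}]
By properties 1 and 2, the solid arrows form a forest in which each tree is directed towards its root. Apply the first inequality of property 3 inductively, starting from the leaves. It bounds the value of $\beta$ at a root by the sum of $\gamma$ over its tree. Different dashed arrows start at different roots. So the sum of $\beta(S)$ over all dashed arrows $S\to T$ is at most $\bar\gamma$. The same induction with the second inequality now gives $\delta(T)\le2\bar\gamma$ for every $T$. Lemma \ref{error} completes the proof.
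\end{proof}

\section{Proof of Theorem \ref{main} and Corollary \ref{ample}}\label{finalsec}

\begin{proof}[Proof of Theorem \ref{main}]
Part 1 follows from Lemma \ref{embed} and Theorem \ref{balls}.

Let $T$ and $T^*$ be the twigs over an orbifold double point. By Lemma \ref{fractions}(1) and Theorem \ref{twigbound},
$$\ell(p,q)=\delta(T)+\delta(T^*)+1\le2248416\,K_X^2+1.$$
As $K_X^2$ is a positive integer, this proves part 2.

The bound on the index follows from Theorem \ref{list} and $p\le2^{\ell(p,q)}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{ample}]
The global Cartier index $I$ is the least common multiple of the local ones, so it divides $n!$. Liu and Rollenske \cite{LR} proved that $8IK_X$ is very ample on every stable surface.
\end{proof}

\begin{remark}
By Lemma \ref{embed}, Theorem \ref{main}(1) also holds for every stable surface that has only Du Val and T-singularities, whether or not it is smoothable. Rana and Urz\'ua \cite{RU} construct such a surface with $p_g=1$, $K^2=1$ and the chain $[2,2,6,2,4]$. So equality occurs in the first inequality of Theorem \ref{balls}.
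\end{remark}

\appendix

\section{Appendix. Smoothing isolated singularities}

The surgery below is standard. We give details because we must keep track of the canonical class, and the link of a log canonical singularity can have $b_1>0$.

\begin{lemma}\label{surgery}
Let $Z$ be a normal projective $\Q$-Gorenstein surface, and let $D=\bigcup D_i$ be a compact curve in its smooth locus. Suppose that the $\Q$-divisor $H=K_Z+\sum h_iD_i$ is ample. Suppose also that each singular point has a $\Q$-Gorenstein deformation whose nearby fibre has at most Du Val points. Then there is a closed symplectic $4$-manifold $(Y,\Omega)$ containing a neighbourhood of $D$, on which $\Omega$ is K\"ahler, such that
$$[\Omega]=K_Y+\sum h_iD_i,\qquad[\Omega]^2=H^2.$$
\end{lemma}

\begin{proof}
Embed $Z$ by a sufficiently divisible multiple $mH$, and let $\omega$ be the Fubini--Study form divided by $m$. Take affine coordinates centred at a singular point. They trivialise $\mathcal O(mH)$, and the connection form determines a primitive $\lambda$ of $\omega$, proportional to $d^c\log(1+|z|^2)$. A small ball cuts out a contractible neighbourhood $U$ disjoint from $D$. The form $\lambda$ defines the canonical contact structure on the link $\partial U$, which does not depend on the embedding \cite{Va}.

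Let $W$ be the Milnor fibre of the given deformation, and assume first that it is smooth. It is a Liouville domain whose boundary is contactomorphic to $\partial U$, by Gray's theorem. Scale its Liouville form down and attach a collar from the symplectisation, so that the contact form on the boundary becomes $\lambda$. Then replace $U$ by $W$. By Stokes' theorem the volume does not change.

Extend $\mathcal O(mH)$ over $W$ as the trivial bundle, with the connection given by the Liouville form. The Chern class of this extension is $m[\Omega]$. On the other hand, $\mathcal O(mH)=\mathcal O(mK_Z)$ over $U$, and a trivialisation over $U$ is unique up to homotopy. Since the deformation is $\Q$-Gorenstein, a generator of $\mathcal O(mK_Z)$ extends to its total space and trivialises $mK_W$. So the extension also has Chern class $m(K_Y+\sum h_iD_i)$.

If $W$ has Du Val points, first replace them by their own Milnor fibres in the same way. Their links have $H^1=0$, and their Milnor fibres are exact and have trivial canonical bundle. So both the primitive and the trivialisation extend.
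\end{proof}

For Wahl singularities the next statement is in \cite{ES}.

\begin{lemma}\label{embed}
Let $X$ be a stable surface with a singular point $\frac1{dp^2}(1,dpq-1)$. Suppose that $X$ is smoothable, with nearby fibre $X'$, or that $X'=X$ has only Du Val and T-singularities. Then $B_{p,q}$ embeds symplectically in a closed connected symplectic $4$-manifold $(M,\omega)$ with
$$K_M=[\omega],\qquad K_M^2=K_X^2,\qquad b^+(M)=2p_g(X')+1.$$
\end{lemma}

\begin{proof}
The singular point is $(xy=z^{dp})/\Z_p$. Its $\Q$-Gorenstein deformation $(xy=z^{dp}+tz^p)/\Z_p$ has a single singular point, of type $\frac1{p^2}(1,pq-1)$. Replace that point by $B_{p,q}$ as above. This gives a Liouville filling $W_0$ of the original link that contains $B_{p,q}$ and has torsion first Chern class.

Embed $X$, or its smoothing family, by a multiple of the canonical class. A small ball around the given point cuts out a region of $X'$ with contact-type boundary. If $X'$ is close enough to $X$, this boundary is contactomorphic to the link. Replace the region by $W_0$, and replace the other singular points of $X'$ by their $\Q$-Gorenstein Milnor fibres.

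All the links involved are rational homology spheres. Both $K$ and $[\omega]$ vanish in the real cohomology of every piece that is removed or inserted. So the equality $K=[\omega]$ and the value of $K^2$ are preserved. Milnor fibres of quotient singularities are negative definite, so all these pieces have $b^+=0$, and $b^+$ is preserved too.
\end{proof}

\end{document}
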